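\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\V}{\mathcal{V}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\Large\bf On the growth of the bialgebra of chord diagrams}

\bigskip

\begin{quote}\small
{\bf Key words.} Vassiliev invariants, bialgebra of chord diagrams, Jacobi diagrams, sandwich elements, width of graphs.

{\bf Abstract.} We prove that the space of rational Vassiliev knot invariants of order at most $n$ has dimension at most $C^n$, where $C$ is an absolute constant. Equivalently, the diagonal of the first term of Vassiliev's spectral sequence for long knots in $\mathbb{R}^d$, $d$ odd, grows at most exponentially. The best earlier bound, due to Zagier, is of order $n!\sqrt n\,(6/\pi^2)^n$. The bound follows from a structure theorem: modulo the AS and IHX relations, a connected diagram with $k$ loops and any number of legs is a linear combination of diagrams of width $O(\sqrt k)$. For string links with $\ell\ge 2$ strands we deduce that the growth is exactly exponential, with a rate between $\ell$ and $C\ell$.
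\end{quote}

\section{Introduction}

\subsection{History of the subject}

The first term of Vassiliev's spectral sequence [V] for the space of long knots in $\mathbb{R}^d$ was described by Tourtchine [T] through Hochschild homology of operads. For odd $d$ the operad is that of Poisson algebras, and the part of its Hochschild homology in bidegrees $(n,2n)$ is the {\it bialgebra of chord diagrams} modulo the four-term relation [T, Section 2.8]. By Kontsevich's theorem [K], [BN1], this bialgebra, divided by the one-term relation, is dual over $\Q$ to the graded space of finite type invariants of knots.

How many such invariants are there? The dimensions of the primitive parts are known up to degree 12, see [Kn] and the table (2.8.5) of [T]:
$$1,\ 1,\ 1,\ 2,\ 3,\ 5,\ 8,\ 12,\ 18,\ 27,\ 39,\ 55.$$
From these data Broadhurst [Br] conjectured exponential growth, with ratio about $1.38$. Dasbach [Da] proved that they grow faster than $e^{c\sqrt n}$ for every $c<\pi\sqrt{2/3}$.

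The upper bounds have all been of factorial size. Chmutov and Duzhin [ChD] obtained $(n-1)!$, and Ng [N] obtained $(n-2)!/2$. Stoimenow [S] and Bollob\'as and Riordan [BR] gained exponential factors. Zagier [Z] found the asymptotics of Stoimenow's spanning set, which gives $O\bigl(n!\sqrt n\,(6/\pi^2)^n\bigr)$. A survey is in [CDM, Section 14.5]. The aim of this work is to replace the factorial by an exponential.

\subsection{Contents. Main results}

Let $\V_n$ be the space of $\Q$-valued Vassiliev invariants of knots of order at most $n$, and $\V_n(\ell)$ the same space for string links with $\ell$ strands.

{\bf Theorem 4.3.1.} {\it There is a constant $C$ such that, for all $n\ge1$, the degree $n$ part of the rational bialgebra of chord diagrams and the space $\V_n$ have dimension at most $C^n$.} $\Box$

{\bf Theorem 4.3.2.} {\it There is a constant $C$ such that, for all $\ell\ge2$,}
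$$\ell\ \le\ \liminf_{n\to\infty}\bigl(\dim \V_n(\ell)\bigr)^{1/n}\ \le\ \limsup_{n\to\infty}\bigl(\dim \V_n(\ell)\bigr)^{1/n}\ \le\ C\ell.\quad\Box$$

Our constant is effective but very large. For knots we do not decide whether the growth is exponential or slower.

Both theorems come from a statement about uni-trivalent (Jacobi) diagrams. We say that a diagram has {\it width} at most $w$ if its trivalent vertices can be ordered so that at most $w$ edges join any initial segment to the remaining trivalent vertices. A typical trivalent graph with $k$ loops has width proportional to $k$.

{\bf Theorem 4.1.1.} {\it Modulo AS and IHX, every connected diagram with $k$ loops and any set of labelled legs is a linear combination of diagrams of width at most $32\sqrt k+65$.} $\Box$

The bound does not depend on the number of legs. So the theorem can be applied again to the two halves of a diagram, then to their halves, and so on. This leaves only exponentially many graphs.

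To prove Theorem 4.1.1 we cut a few edges and call the resulting legs {\it active}. We then try to remove vertices next to the active legs without making these legs more numerous. The obstructions are linear functionals that we call {\it sandwiches} (Section 1). Section 2 contains two computations with trees. In Section 3 we use them to show that a sandwich with many active legs is alternating in most of them. At the same time we show that one can get past such an obstruction by adding a single active leg, while removing about $\sqrt k$ loops. This can happen only about $\sqrt k$ times, which gives the results of Section 4.

\subsection{Sources of the method}

Spaces of connected diagrams with labelled legs were studied by Vogel [Vo]. Diagrams with two sorts of legs are used, for another purpose, by Kuperberg [Ku]. Lemma 1.2.2 is a form of the semidirect decomposition of the infinitesimal pure braid Lie algebra [Ko]. Sandwiches are modelled on Kostrikin's elements $y$ of a Lie algebra with $(\operatorname{ad}y)^2=0$, see [Kos]. That small separators force a class of graphs to be of exponential size is a known principle, see [DN]; we reprove the case we need. Apart from these ideas, the proof uses only the standard dictionary between invariants and diagrams, recalled in Section 4.3.

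\subsection{Notations}

All vector spaces are over $\Q$. We denote by

$F^k(A,P)$ the space of connected diagrams with $k$ loops, active legs $A$ and passive legs $P$;

$t_{ij}$ and $x_i$ the operators that add a chord and a bead;

$(p\,q)$ the transposition of the labels $p$ and $q$, acting on diagrams;

$Tu$ the composite of a linear functional $T$ with an operator $u$.

\section{Diagrams with active and passive legs}

\subsection{The spaces of diagrams}

A {\it diagram} is a finite uni-trivalent graph with a cyclic order at each trivalent vertex. The univalent vertices are called {\it legs}, and from now on ``vertex'' means ``trivalent vertex''. A component without vertices is a {\it strut}. The number of {\it loops} is the first Betti number. For a finite set $L$, let $F^k(L)$ be the span of the connected diagrams with $k$ loops and legs labelled bijectively by $L$, modulo AS and IHX. It is finite dimensional, and it is zero for $k<0$.

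If a diagram is cut along some edges, a relation in one of the pieces gives a relation for the whole diagram. We often use the following standard consequence of IHX, called {\it sliding}. Let $X$ be a subdiagram, and attach one free end of an edge in turn to each of the edges leaving $X$. With suitable signs, the sum of the resulting diagrams is zero.

Trees are written in Lie notation. A rooted tree is a Lie monomial in its legs, and $\langle\alpha,\beta\rangle$ is the tree obtained by joining the roots of $\alpha$ and $\beta$. Then AS and IHX say that the bracket is a Lie bracket and that $\langle\,,\rangle$ is symmetric and invariant.

{\bf Lemma 1.1.1.} {\it Let $k\ge1$ and $j\in L$. Then $F^k(L)$ is spanned by the diagrams in which the vertex adjacent to $j$ lies on a cycle.} $\Box$

{\bf Proof of Lemma 1.1.1:} Take a shortest path from $j$ to a cycle, and suppose that its first vertex $v$ lies on no cycle. The edge at $v$ which is not on the path is a bridge. Detach it from $v$, and slide its end over the component containing $j$. In each resulting term this end is attached next to a leg other than $j$, so $j$ is nearer to a cycle. We conclude by induction. $\Box$

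\subsection{Chords and beads}

We now divide the legs into a set $A$ of {\it active} legs and a set $P$ of {\it passive} legs, and write $F^k(A,P)=F^k(A\sqcup P)$. Think of a diagram $D$ as a multilinear function of its legs.

For $i\in A$ and a new passive label $x$, the {\it bead} $x_i$ attaches a leg $x$ to the edge at $i$. Thus $x_iD=D(\dots,[x,i],\dots)$. For distinct $i,j\in A$, the {\it chord} $t_{ij}=t_{ji}$ attaches in the same way the two ends of a new edge to the edges at $i$ and at $j$. It raises the number of loops by one.

A {\it word on} $J\subset A$ is a product of chords $t_{ij}$ and beads $x_i$ with $i,j\in J$. Its leftmost letter is the one nearest to the legs. Operators involving disjoint sets of active legs commute, and IHX gives
$$[t_{ij},\,t_{bi}+t_{bj}]=0,\qquad [t_{ij},\,x_i+x_j]=0. \eqno(1.2.1)$$

{\bf Lemma 1.2.2.} {\it Let $u$ be a word on $J$, let $i\in J$, and let $b\notin J$ be an active leg. Then $u\,t_{bi}$ is a linear combination of products
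$$x^1_b\cdots x^r_b\;t_{bj}\;u',$$
where $r\ge0$, $j\in J$, and $u'$ is a word on $J\cup\{b\}$.} $\Box$

{\bf Proof of Lemma 1.2.2:} Let $\mathcal{I}$ be the span of the words in the letters $t_{bj}$ $(j\in J)$ and $x_b$ that contain at least one chord. By (1.2.1),
$$[t_{ij},t_{bi}]=[t_{bi},t_{bj}],\qquad [x_i,t_{bi}]=[t_{bi},x_b].$$
The other commutators of a letter on $J$ with one of the letters $t_{bj}$, $x_b$ vanish. Hence $[g,\mathcal I]\subset\mathcal I$ for every letter $g$ on $J$. Moving the letters of $u$ to the right one at a time, we write $u\,t_{bi}$ as a sum of elements of $\mathcal I$ multiplied on the right by words on $J$. $\Box$

\subsection{Sandwiches}

{\bf Definition 1.3.1.} A {\it sandwich} is a linear functional $T$ on $F^k(A,P)$, with $k\ge1$, such that $Tt_{ij}=0$ for all distinct $i,j\in A$ and $Tx_i=0$ for all $i\in A$, $x\in P$. $\Box$

Sandwiches form a vector space, stable under the permutations of $A$.

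{\bf Lemma 1.3.2.} {\it A sandwich vanishes on every diagram in which an active leg shares its vertex with another leg, and on every diagram in which two active legs are attached at adjacent vertices.} $\Box$

{\bf Proof of Lemma 1.3.2:} There are four cases.

1) If $i\in A$ and $x\in P$ share a vertex, the diagram is $\pm x_iD'$.

2) If $i,j\in A$ are attached at the two ends of an edge that lies on a cycle, the diagram is $\pm t_{ij}D'$, with $D'$ connected.

3) Let $i,j\in A$ share a vertex. Erase $i$, apply Lemma 1.1.1 to $j$, and put $i$ back. Now slide $i$ across the next vertex, which lies on a cycle. We obtain two diagrams of case 2).

4) Let $i,j\in A$ be attached at the two ends of a bridge. Slide $i$ away from $j$, over the whole part of the diagram on its side of the bridge. We obtain diagrams of cases 1) and 3). $\Box$

\section{Two computations with trees}

In this section the legs of a tree are either active or {\it inner}. The inner legs will later be glued to the rest of a diagram. The sign $\equiv$ means equality modulo AS, IHX, and the trees with two active legs at the same vertex or at adjacent vertices. By Lemma 1.3.2, we may use $\equiv$ on any subtree when we evaluate a sandwich.

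For an active leg $y$ we write $y\alpha=[y,\alpha]$. Then $y$ acts as a derivation, and $yy'\alpha\equiv0$ for all active $y,y'$ and all $\alpha$. Applying $yy'$ to $[\alpha,\beta]$ we get
$$[y\alpha,y'\beta]+[y'\alpha,y\beta]\equiv0. \eqno(2.0.1)$$

\subsection{Clusters}

A {\it saturated monomial} of length $s$ is a Lie monomial in the elements $y_1c_1,\dots,y_sc_s$, each used once, where the $y_i$ are active legs and the $c_i$ are inner legs. Such a monomial $M$ has two properties.

(i) If $y$ is one of the $y_i$, and $\alpha$ is $M$ with $y$ erased, then $M\equiv y\alpha$. Indeed, when $y\alpha$ is expanded by the Leibniz rule, all the other terms are $\equiv0$.

(ii) $M$ is alternating in $y_1,\dots,y_s$ modulo $\equiv$. To exchange $y$ and $y'$, take the smallest bracket in $M$ containing both, write it as $[y\alpha,y'\beta]$ by (i), and apply (2.0.1).

{\bf Definition 2.1.1.} A {\it cluster on} a non-empty set $S$ is a tree with the set $S$ of active legs and with $|S|+1$ inner legs. Its {\it frame} is the tree spanned by the inner legs, with the active legs erased. A {\it comb} is a cluster with frame
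$$\langle c_0,[c_1,[c_2,\dots,[c_{s-1},c_s]\dots]]\rangle,\qquad s=|S|.$$
For $s\ge4$, the $s-3$ legs $c_2,\dots,c_{s-2}$ are the {\it middle legs} of the comb. $\Box$

{\bf Lemma 2.1.2.} {\it The following statements hold modulo $\equiv$.

{\rm1)} A tree with $s\ge2$ active legs and $s$ inner legs is zero.

{\rm2)} If $c$ is any inner leg of a cluster, the cluster is a linear combination of trees $\langle c,M\rangle$ with the same frame and with $M$ saturated. In particular a cluster is alternating in its active legs.

{\rm3)} Every cluster is a linear combination of combs.

{\rm4)} Let $y\in S$ and $|S|\ge2$. Up to the names of the inner legs, a cluster on $S$ is a linear combination of clusters $K't_{yb}$, where $K'$ is a cluster on $S\setminus\{y\}$ and $b$ is an inner leg of $K'$.} $\Box$

Here $K't_{yb}$ is obtained from $K'$ by adding a strut from $y$ to a new inner leg, and joining this strut by a chord to the edge at $b$.

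{\bf Proof of Lemma 2.1.2:} Root the tree at an inner leg $c$. Unless the tree is already $\equiv0$, every active leg appears as a derivation applied to a monomial that contains an inner leg. Expand all these derivations by the Leibniz rule. A term survives only if the active legs land on distinct inner legs other than $c$. This proves 1) and 2). Statement 3) follows from 2) and the Jacobi identity for the elements $y_ic_i$.

For 4), take an innermost bracket of a saturated monomial. By (ii) we may assume that it is $[y'c',yc'']$, and by (i) this is $y'[c',yc'']$. Replacing $[c',yc'']$ by one inner leg $b$ gives the cluster $K'$. $\Box$

\subsection{Two clusters joined by a chord}

The next lemma is the central identity of the paper.

{\bf Lemma 2.2.1.} {\it Let $K$ be a comb on $S$, let $a$ be a middle leg of $K$, and let $p_1,\dots,p_4\in S$ be distinct. Let $K'$ be a cluster on four further active legs $q_1,\dots,q_4$, and let $b$ be an inner leg of $K'$. Denote by $KK't_{ab}$ the tree obtained by joining the edges at $a$ and $b$ by a chord. Then}
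$$\prod_{i=1}^4\bigl(1+(p_i\,q_i)\bigr)\;KK't_{ab}\equiv0.\quad\Box$$

{\bf Proof of Lemma 2.2.1:} We record the symmetrization by giving $p_i$ and $q_i$ the same name. Let the four names be $y,w,v,v'$. A tree in which each name occurs twice stands for the sum of its 16 labellings. By (2.0.1) we then have
$$[y\alpha,y\beta]\equiv0,\qquad [w\alpha,w\beta]\equiv0. \eqno(2.2.2)$$
By (ii), a saturated monomial with a repeated name is $\equiv0$. Put
$$\Phi(\alpha_1,\alpha_2,\alpha_3,\alpha_4)=\bigl\langle[y\alpha_1,\alpha_2],[y\alpha_3,\alpha_4]\bigr\rangle,\qquad \alpha\circ\beta=[w\alpha,\beta].$$

{\it Step 1. The form $\Phi$ is symmetric.} It is unchanged when $(\alpha_1,\alpha_2)$ is exchanged with $(\alpha_3,\alpha_4)$. It equals $-\langle\alpha_2,[y\alpha_1,[y\alpha_3,\alpha_4]]\rangle$, which is symmetric in $\alpha_1,\alpha_3$ by (2.2.2). It is also symmetric in $\alpha_3,\alpha_4$, because $[y\alpha_3,\alpha_4]-[y\alpha_4,\alpha_3]=y[\alpha_3,\alpha_4]$ commutes with $y\alpha_1$. These permutations generate the symmetric group. In particular, $\Phi$ vanishes as soon as $y$ kills one of its arguments.

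{\it Step 2. A form in three pairs.} The element $\alpha\circ\beta-\beta\circ\alpha=w[\alpha,\beta]$ is killed by $y$. So is $\alpha\circ(\beta\circ\gamma)$, since
$$y\bigl(\alpha\circ(\beta\circ\gamma)\bigr)\equiv[w\alpha,[w\beta,y\gamma]]\equiv[w\alpha,w[\beta,y\gamma]]\equiv0. \eqno(2.2.3)$$
For six elements $\alpha_1,\dots,\alpha_6$ put
$$h(12|34|56)=\Phi(\alpha_1,\alpha_2,\alpha_3\circ\alpha_4,\alpha_5\circ\alpha_6).$$
This is symmetric within each pair, and symmetric in the last two pairs.

The inner derivation $[w\alpha_3,\,\cdot\,]$ preserves $\langle\,,\rangle$. It commutes with $y$, because $yw\alpha_3\equiv0$. So the sum of its actions on the four arguments of $\Phi(\alpha_1,\alpha_2,\alpha_4,\alpha_5\circ\alpha_6)$ is zero. The action on the last argument gives zero by (2.2.3). Therefore
$$h(12|34|56)+h(14|23|56)+h(24|13|56)\equiv0. \eqno(2.2.4)$$
For $\{i,j,i',j'\}=\{1,2,3,4\}$ write $f_{ij}=h(i'j'|ij|56)$. Relation (2.2.4) and its images under permutations say that $\sum_{j\ne i}f_{ij}\equiv0$ for each $i$. Adding these relations for $i=1,2$ and subtracting those for $i=3,4$ gives $f_{12}\equiv f_{34}$. Thus $h$ is symmetric in all three pairs. Consequently (2.2.4) holds whichever pair is kept fixed:
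$$h(12|34|56)+h(12|36|45)+h(12|46|35)\equiv0. \eqno(2.2.5)$$

{\it Step 3. Conclusion.} By Lemma 2.1.2 we may assume that $K=\langle a,M\rangle$ and $K'=\langle b,M'\rangle$, with $M,M'$ saturated. Since $a$ is a middle leg, $M$ is the bracket of two saturated monomials, {\it each of length at least two}. By (i) and (ii) we may therefore assume that
$$M=[w\alpha,y\alpha']\equiv y(\alpha\circ\alpha'),$$
where $w\alpha$ is saturated and contains $v$, and $y\alpha'$ is saturated and contains $v'$. By the Jacobi identity, (i) and (ii), we may also assume that
$$M'=[wc,y\beta]\equiv y(c\circ\beta),$$
where $c$ is an inner leg, and $y\beta$ is saturated and contains both $v$ and $v'$. Up to sign our tree is $\langle[M,a],[M',b]\rangle\equiv\Phi(a,b,\alpha\circ\alpha',c\circ\beta)$. By (2.2.5) this equals
$$-\Phi(a,b,\alpha\circ\beta,\alpha'\circ c)-\Phi(a,b,\alpha'\circ\beta,\alpha\circ c).$$
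Now $y(\alpha\circ\beta)\equiv[w\alpha,y\beta]$ is saturated and contains $v$ twice. Likewise $y(\alpha'\circ\beta)\equiv[w\alpha',y\beta]$ is saturated and contains $v'$ twice. Both are zero, so both terms vanish by Step 1. $\Box$

\section{The structure of sandwiches}

\subsection{Passing to fewer loops}

Let $K$ be a cluster on $S\subset A$, with set $I$ of inner legs. Gluing along $I$ makes it an operator
$$K:F^{k-|S|}\bigl((A\setminus S)\sqcup I,\,P\bigr)\longrightarrow F^k(A,P).$$

{\bf Definition 3.1.1.} A non-empty set $S\subset A$ is {\it visible} for a sandwich $T$ if $TK\ne0$ for some cluster $K$ on $S$. $\Box$

If $T\neq0$, every one-element set is visible, by Lemma 1.1.1. A non-empty subset of a visible set is visible, by Lemma 2.1.2, 4).

{\bf Lemma 3.1.2.} {\it Let $T$ be a sandwich on $F^k(A,P)$. Let $S\ne A$ be a visible set, maximal under inclusion, and let $K$ be a cluster on $S$ with $TK\ne0$. Choose any subset $J$ of the set $I$ of inner legs of $K$, and declare the legs of $J$ active and those of $I\setminus J$ passive. Then there is a word $u$ on $J$ such that
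$$\varphi=TKu$$
is a non-zero sandwich. Its set of active legs is $(A\setminus S)\sqcup J$, and its number of loops $k'$ satisfies $1\le k'\le k-|S|$.} $\Box$

{\bf Proof of Lemma 3.1.2:} Let $y\in A\setminus S$. For every passive leg $x$ we have
$$TKx_y=0. \eqno(3.1.3)$$
If $x\in P$, this holds because $x_y$ commutes with $K$. If $x\in I\setminus J$, then in $Kx_y$ the leg $y$ is attached directly to an inner edge of $K$. This forms a tree with $|S|+1$ active and $|S|+1$ inner legs, which vanishes by Lemma 2.1.2, 1).

Next we claim that, for every word $u$ on $J$,
$$TKu\,x_y=0,\qquad TKu\,t_{yy'}=0\quad(y'\in A\setminus S),\qquad TKu\,t_{yi}=0\quad(i\in J). \eqno(3.1.4)$$
The first two equalities follow by commutation. For the third, Lemma 1.2.2 writes $u\,t_{yi}$ in terms of words beginning with some $x_y$ or some $t_{yj}$, $j\in J$. The former are killed by (3.1.3). The latter are killed because $Kt_{yj}$ is a cluster on $S\cup\{y\}$, and $S$ is maximal.

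Each letter of a word uses up a loop or a passive leg. So there is a longest word $u$ on $J$ with $\varphi=TKu\ne0$. By this choice and (3.1.4), $\varphi$ kills all chords and beads. It remains to prove that $k'\ge1$.

Suppose that $k'=0$, so that $\varphi$ is a functional on trees. These trees have at least three legs unless they are struts, and a strut is treated in the last paragraph. Sliding $y$ shows that the trees are spanned by those in which $y$ shares its vertex with another leg $i$. If $i$ is passive, $\varphi$ vanishes on such a tree by (3.1.4). If $i\in A\setminus S$, it vanishes by Lemma 1.3.2 for $T$.

Let $i\in J$, and let $E$ be the tree. In the diagram $KuE$ consider the path that runs from the inner leg $i$ of $K$, through the letters of $u$ involving $i$, to the vertex of $y$. Move $y$ along this path towards $K$, past the beads. Passing a bead $x$ creates an extra term in which $x$ and $y$ meet at a vertex, and $T$ kills this term for the reasons given in the proof of (3.1.3). If $y$ reaches $K$, we get zero by Lemma 2.1.2, 1). Otherwise $y$ arrives next to the end of a chord. Write $u=u_1t_{ii'}u_2$, where $t_{ii'}$ is that chord. The diagram is now $Ku_1E_1$, where $E_1$ has the legs $y$ and $i$ at the two ends of an edge. This edge lies on a cycle through the chord. So $E_1=\pm t_{yi}E_2$, and $TKu_1E_1=0$ by (3.1.4).

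Finally let $E$ be a strut, with ends $y$ and $z$. The diagram $uE$ has all the legs of $I$, so it has at least three legs. Hence $u$ is not empty, $z\in J$, and $u$ consists of beads on $z$. In $uE$ the leg $y$ shares a vertex with the last bead, so $TKuE=0$ by (3.1.3). In all cases $\varphi=0$, a contradiction. $\Box$

\subsection{The main induction}

Fix an integer $m\ge5$, and put $\rho(k)=3k/m$.

{\bf Theorem 3.2.1.} {\it Let $T$ be a non-zero sandwich on $F^k(A,P)$, where $P$ is arbitrary and
$$m\ge2\rho(k)+4,\qquad |A|\ge5m+\rho(k). \eqno(3.2.2)$$

{\rm a)} If $\tau_1,\dots,\tau_R$ are disjoint transpositions of $A$ with $T\prod_i(1+\tau_i)\ne0$, then $R\le\rho(k)$.

{\rm b)} Let $1\le l\le m$. If $T$ is alternating in a set $V\subset A$ with $|V|\ge l+\rho(k)$, then every $l$-element subset of $V$ is visible.

{\rm c)} Some $m$-element subset of $A$ is visible.} $\Box$

{\bf Proof of Theorem 3.2.1:} We use strong induction on $k$, for all $A$ and $P$ at once, and write $\rho=\rho(k)$. Choose disjoint transpositions $\tau_1,\dots,\tau_R$, with $R$ as large as possible, such that
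$$T'=T\prod_{i=1}^R(1+\tau_i)\ne0.$$
Then $T'$ is a sandwich, invariant under each $\tau_i$. By the maximality of $R$, it is alternating in the set $W$ of the $|A|-2R$ active legs fixed by all the $\tau_i$. In Steps 1--3, ``visible'' refers to $T'$.

When Lemma 3.1.2 is applied with $J=I$, it gives a sandwich with fewer loops and $|A|+1$ active legs. The induction hypothesis applies to it.

{\it Step 1. If $|W|\ge2m+\rho$, then all $m$-element subsets of $W$ are visible.} By alternation it is enough to find one. Let $S$ be a maximal visible set. If $|S\cap W|\ge m$ we are done. Otherwise $|W\setminus S|\ge m+\rho$, and Lemma 3.1.2 with $J=I$ gives a sandwich $\varphi=T'Ku$. It is alternating in $W\setminus S$, because permutations of $A\setminus S$ commute with $Ku$. By b) for $\varphi$, there is a cluster $K'$ on $m$ legs of $W\setminus S$ with $T'KuK'\ne0$. Since $K'$ commutes with $Ku$, we get $T'K'\ne0$.

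{\it Step 2. Some visible set has at least $m$ elements.} Suppose not. Take a maximal visible set $S$, and $\varphi=T'Ku$ as above. Fewer than $m$ of the $\tau_i$ meet $S$. The others leave $\varphi$ invariant, so by a) for $\varphi$ there are at most $\rho$ of them. Hence $R\le m+\rho$, and
$$|W|\ge 5m+\rho-2(m+\rho)=3m-\rho\ge2m+\rho.$$
Step 1 now gives a contradiction.

{\it Step 3. Proof of} a). By Step 2 there is a maximal visible set $S$ with $|S|\ge m$. By Lemma 2.1.2, 3), there is a comb $K$ on $S$ with $T'K\ne0$. Since $K$ is alternating, no $\tau_i$ has both its legs in $S$. If $S=A$, this gives $R=0$. So assume $S\ne A$. Let $R_1$ of the $\tau_i$ have one leg in $S$, and let $R_0$ have none. Then $R=R_0+R_1$. Let $Q\subset A\setminus S$ be the set of the $R_1$ legs that are paired with legs of $S$.

Apply Lemma 3.1.2, now taking for $J$ the set of {\it middle} legs of $K$. The sandwich $\varphi=T'Ku$ has $|A|-3$ active legs and $k'\le k-m$ loops. Thus
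$$\rho(k')\le\rho-3.$$
So (3.2.2) holds for $\varphi$, and the induction hypothesis applies.

Choose disjoint transpositions $\sigma_1,\dots,\sigma_s$, each exchanging a leg of $Q$ with a leg of $J$, with $s$ as large as possible, such that
$$\psi=\varphi\prod_{j=1}^s(1+\sigma_j)\ne0.$$
The functional $\varphi$ is invariant under the $R_0$ transpositions $\tau_i$ that miss $S$, and these are disjoint from the $\sigma_j$. By a) for $\varphi$,
$$R_0+s\le\rho(k')\le\rho-3.$$
It is therefore enough to show that $R_1\le s+3$.

Suppose that $R_1\ge s+4$. Let $V$ be the set of legs of $Q\cup J$ fixed by all the $\sigma_j$. It contains four legs $q_1,\dots,q_4$ of $Q$. It also contains at least $m-3-s\ge\rho+1$ legs of $J$; let $a$ be one of them. By the maximality of $s$, the sandwich $\psi$ changes sign under every transposition between $V\cap Q$ and $V\cap J$. Hence it is alternating in $V$. Since $|V|\ge5+\rho$, statement b) for $\psi$ shows that $\{q_1,\dots,q_4,a\}$ is visible for $\psi$.

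By Lemma 2.1.2, 4), we get $\psi K't_{ab}\ne0$ for some cluster $K'$ on $\{q_1,\dots,q_4\}$ and some inner leg $b$ of $K'$. The $\sigma_j$ commute with $K't_{ab}$, and $K'$ commutes with $u$. Therefore
$$T'KK'u\,t_{ab}\ne0.$$
By Lemma 1.2.2 there is $a'\in J$ such that
$$T'KK'\,x^1_b\cdots x^r_b\,t_{a'b}\ne0.$$
Slide the beads $x^1,\dots,x^r$, one after another, over the tree $K'$. A bead that lands at one of the legs $q_i$ gives zero, by (3.1.3). A bead that lands at an inner leg other than $b$ commutes with $t_{a'b}$. It follows that
$$T'KK't_{a'b}\ne0.$$
But $a'$ is a middle leg of $K$, and $T'$ is invariant under four disjoint transpositions $(p_i\,q_i)$ with $p_i\in S$. This contradicts Lemma 2.2.1, and a) is proved.

{\it Step 4. Proof of} b) {\it and} c). By a), $|W|\ge5m-\rho\ge2m+\rho$. By Step 1, every non-empty subset of $W$ with at most $m$ elements is visible for $T'$. It is then visible for $T$, since a cluster on it commutes with the $\tau_i$. This proves c).

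Let $T$ be alternating in $V$. Then no $\tau_i$ has both legs in $V$, so $|V\cap W|\ge|V|-R\ge l$. Thus one $l$-element subset of $V$ is visible for $T$, and by alternation all of them are. $\Box$

{\bf Corollary 3.2.3.} {\it If $k\ge1$ and {\rm(3.2.2)} holds, then $F^k(A,P)$ is spanned by the images of the chords, of the beads, and of the clusters on $m$ legs.} $\Box$

{\bf Proof of Corollary 3.2.3:} A functional that vanishes on all these images is a sandwich with no visible set of $m$ elements. It is zero by Theorem 3.2.1, c). $\Box$

\section{Width and dimension}

\subsection{Reduction to diagrams of small width}

{\bf Theorem 4.1.1.} {\it Modulo AS and IHX, every connected diagram with $k$ loops and any set of labelled legs is a linear combination of diagrams of width at most $32\sqrt k+65$.} $\Box$

{\bf Proof of Theorem 4.1.1:} By the Jacobi identity, a tree is a combination of trees whose vertices lie along one path. This settles $k=0$. Let $k\ge1$, and put $m=\lceil\sqrt{6k}\,\rceil+4$. Then $m(m-4)\ge6k$. So $m\ge2\rho(k')+4$ and $6m\ge5m+\rho(k')$ for all $k'\le k$.

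Declare all the legs of the diagram passive. Cut $\min(k,3m)$ edges outside a spanning tree, and declare the new legs active. If loops remain, there are $6m$ active legs, and Corollary 3.2.3 applies. It writes the cut diagram as a sum of terms $gE$, where $g$ is a chord, a bead, or a cluster on $m$ legs. Apply the corollary to $E$, with the inner legs of a cluster counted as active, and continue until a tree is reached. The number of active legs never decreases, so (3.2.2) holds throughout.

Only a cluster changes the number of active legs. It adds one, and it uses up $m$ loops. So this number never exceeds $6m+k/m\le7m$. We obtain a combination of diagrams $g_1g_2\cdots g_rE$, where $E$ is a tree, which we may take with its vertices along a path. Now glue the cut edges back.

Order the vertices by listing those of $g_1$, then those of $g_2$, and so on, and finally those of $E$ along the path. An edge from a vertex of $g_1,\dots,g_i$ to a later vertex is the edge at an active leg of $g_{i+1}\cdots g_rE$. There are at most $7m$ such edges. Each $g_i$ has at most $2m-1$ vertices, and adding one vertex to an initial segment adds at most three edges to the count. Along $E$ the count is at most $7m+1$. So the width is at most $13m\le13(\sqrt{6k}+5)\le32\sqrt k+65$. $\Box$

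\subsection{A spanning set of exponential size}

By a {\it graph} we mean here an isomorphism class of uni-trivalent graphs, without labels or cyclic orders.

{\bf Theorem 4.2.1.} {\it There are a constant $c\geq 1$ and sets $\G_n$ of graphs, $|\G_n|\le c^n$, with the following property. Modulo AS and IHX, every diagram with $n$ vertices, with labelled legs and without struts, connected or not, is a linear combination of diagrams whose graphs belong to $\G_n$.} $\Box$

{\bf Proof of Theorem 4.2.1:} Let $\G_0$ consist of the empty graph, and $\G_1$ of the two connected graphs with one vertex. For $n\ge2$ put $n'=\lfloor n/2\rfloor$ and $n''=\lceil n/2\rceil$. Let $\G_n$ consist of the graphs obtained from a graph of $\G_{n'}$ and a graph of $\G_{n''}$ by gluing at most $100\sqrt n$ legs of the first to legs of the second.

Take a diagram with $n\ge2$ vertices. Each of its components has at most $n$ loops. Apply Theorem 4.1.1 to the components, and list their vertices one component after another. The diagram becomes a combination of diagrams of width at most $100\sqrt n$. In each of them, cut the edges between the first $n'$ vertices and the others, and label the new legs. The induction hypothesis applies to the two halves. Gluing them back proves the spanning property.

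Each half has at most $3n$ legs, so there are at most $(10n^2)^{100\sqrt n}$ ways to glue. Thus $a_n=\log|\G_n|$ satisfies
$$a_n\le a_{n'}+a_{n''}+100\sqrt n\,\log(10n^2).$$
Choose $\gamma$ so that the last term is at most $\gamma n^{3/4}/6$ for all $n\ge2$. Since $n'/n$ and $n''/n$ lie between $1/3$ and $2/3$, concavity gives
$$(n')^{3/4}+(n'')^{3/4}\ge\bigl((1/3)^{3/4}+(2/3)^{3/4}\bigr)n^{3/4}\ge\tfrac76\,n^{3/4}.$$
Starting from $a_1=\log2\le1$, we get by induction $a_n\le(\gamma+1)n-\gamma n^{3/4}$. So we may take $c=e^{\gamma+1}$. $\Box$

\subsection{Invariants of finite type}

The {\it degree} of a diagram is half the total number of its vertices and legs. Let $\B_n(\ell)$ be the span, modulo AS and IHX, of the diagrams of degree $n$ whose legs are coloured by $1,\dots,\ell$ and whose components all have legs. We use three known facts.

1) The degree $n$ part of the rational bialgebra of chord diagrams is isomorphic to $\B_n(1)$, and $\V_n/\V_{n-1}$ embeds in its dual [BN1].

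2) The space $\V_n(\ell)/\V_{n-1}(\ell)$ embeds in the dual of $\B_n(\ell)$ [BN2].

3) The Milnor invariants of length $n+1$ of string links have order at most $n$. They span a space of dimension at least $\ell\lambda_n-\lambda_{n+1}$, where $\lambda_n$ is the dimension of the degree $n$ part of the free Lie algebra on $\ell$ generators [BN2], [HM].

{\bf Theorem 4.3.1.} {\it There is a constant $C$ such that, for all $n\ge1$, the degree $n$ part of the rational bialgebra of chord diagrams and the space $\V_n$ have dimension at most $C^n$.} $\Box$

{\bf Proof of Theorem 4.3.1:} In $\B_n(1)$ a diagram is determined up to sign by its graph. By Theorem 4.2.1, this space is spanned by disjoint unions of struts with a graph of $\G_j$, $j<2n$. The number of struts is determined by the degree. So $\dim\B_n(1)\le2n\,c^{2n}$. Apply 1), and sum over the degrees up to $n$. $\Box$

{\bf Theorem 4.3.2.} {\it There is a constant $C$ such that, for all $\ell\ge2$,}
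$$\ell\ \le\ \liminf_{n\to\infty}\bigl(\dim \V_n(\ell)\bigr)^{1/n}\ \le\ \limsup_{n\to\infty}\bigl(\dim \V_n(\ell)\bigr)^{1/n}\ \le\ C\ell.\quad\Box$$

{\bf Proof of Theorem 4.3.2:} By Witt's formula, $\ell\lambda_n-\lambda_{n+1}\sim\ell^{n+1}/n^2$. With 3) this gives the lower bound.

A connected diagram of degree $n$ has at most $n+1$ legs, and the relations preserve the number of components. By Theorem 4.2.1, the connected part of $\B_n(\ell)$ has dimension $p_n\le2n\,c^{2n}\ell^{n+1}$. The algebra $\bigoplus_n\B_n(\ell)$ is the symmetric algebra on its connected part. Its Poincar\'e series $\prod_n(1-z^n)^{-p_n}$ therefore converges for $|z|<1/(c^2\ell)$. With 2) this gives the upper bound, with $C=c^2$. $\Box$

{\bf Remark 4.3.3.} Theorem 4.2.1 also covers diagrams without legs. It therefore gives an exponential bound for the rational finite type invariants of integral homology 3-spheres, whose graded pieces embed in the duals of the spaces of trivalent diagrams [GO]. $\Box$

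\bigskip
\centerline{\bf References}

\begin{itemize}\small

\item[{[BN1]}] D.~Bar-Natan, {\it On the Vassiliev knot invariants}, Topology 34 (1995), 423--472.

\item[{[BN2]}] D.~Bar-Natan, {\it Vassiliev homotopy string link invariants}, J. Knot Theory Ramifications 4 (1995), 13--32.

\item[{[BR]}] B.~Bollob\'as, O.~Riordan, {\it Linearized chord diagrams and an upper bound for Vassiliev invariants}, J. Knot Theory Ramifications 9 (2000), 847--853.

\item[{[Br]}] D.~J.~Broadhurst, {\it Conjectured enumeration of Vassiliev invariants}, q-alg/9709031.

\item[{[CDM]}] S.~Chmutov, S.~Duzhin, J.~Mostovoy, {\it Introduction to Vassiliev Knot Invariants}, Cambridge University Press, 2012; arXiv:1103.5628.

\item[{[ChD]}] S.~V.~Chmutov, S.~V.~Duzhin, {\it An upper bound for the number of Vassiliev knot invariants}, J. Knot Theory Ramifications 3 (1994), 141--151.

\item[{[Da]}] O.~T.~Dasbach, {\it On the combinatorial structure of primitive Vassiliev invariants, III. A lower bound}, Commun. Contemp. Math. 2 (2000), 579--590.

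\item[{[DN]}] Z.~Dvo\v r\'ak, S.~Norine, {\it Small graph classes and bounded expansion}, J. Combin. Theory Ser. B 100 (2010), 171--175.

\item[{[GO]}] S.~Garoufalidis, T.~Ohtsuki, {\it On finite type 3-manifold invariants III: manifold weight systems}, Topology 37 (1998), 227--243.

\item[{[HM]}] N.~Habegger, G.~Masbaum, {\it The Kontsevich integral and Milnor's invariants}, Topology 39 (2000), 1253--1289.

\item[{[K]}] M.~Kontsevich, {\it Vassiliev's knot invariants}, Adv. Soviet Math. 16, part 2 (1993), 137--150.

\item[{[Kn]}] J.~A.~Kneissler, {\it The number of primitive Vassiliev invariants up to degree twelve}, q-alg/9706022.

\item[{[Ko]}] T.~Kohno, {\it S\'erie de Poincar\'e--Koszul associ\'ee aux groupes de tresses pures}, Invent. Math. 82 (1985), 57--75.

\item[{[Kos]}] A.~I.~Kostrikin, {\it Around Burnside}, Springer, 1990.

\item[{[Ku]}] G.~Kuperberg, {\it Odd Vassiliev invariants vanish at four loops}, arXiv:2608.11334.

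\item[{[N]}] K.~Y.~Ng, {\it Groups of ribbon knots}, Topology 37 (1998), 441--458.

\item[{[S]}] A.~Stoimenow, {\it Enumeration of chord diagrams and an upper bound for Vassiliev invariants}, J. Knot Theory Ramifications 7 (1998), 93--114.

\item[{[T]}] V.~Tourtchine, {\it Sur l'homologie des espaces de n\oe uds non-compacts}, math/0010017.

\item[{[V]}] V.~A.~Vassiliev, {\it Cohomology of knot spaces}, in: Theory of Singularities and its Applications, Adv. Soviet Math. 1 (1990), 23--69.

\item[{[Vo]}] P.~Vogel, {\it Algebraic structures on modules of diagrams}, J. Pure Appl. Algebra 215 (2011), 1292--1339.

\item[{[Z]}] D.~Zagier, {\it Vassiliev invariants and a strange identity related to the Dedekind eta-function}, Topology 40 (2001), 945--960.

\end{itemize}

\end{document}
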